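# The blow-up masses of the sinh-Poisson equation in planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which pairs of masses are attained by sign-changing blow-up solutions of the sinh-Poisson equation in every smooth bounded planar domain. The pair $(8\pi p,8\pi q)$ occurs in every domain if and only if $(p-q)^2\le p+q$. In a domain with a hole, every pair occurs. In a generic domain all blow-up is simple. This gives equilibria of arbitrarily many counter-rotating unit vortices without any symmetry, and disproves a conjecture of Grossi and Pistoia. We also compute the Leray–Schauder degree for all masses.

## 1. Introduction

Let $\Omega\subset\mathbb R^2=\mathbb C$ be a smooth bounded domain. We study
$$\Delta u+\varepsilon^2(e^u-e^{-u})=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1}$$
The *masses* of a solution are $m_1=\frac{\varepsilon^2}{8\pi}\int e^u$ and $m_2=\frac{\varepsilon^2}{8\pi}\int e^{-u}$. Let $G(x,y)=-4\log|x-y|+H(x,y)$ be the Dirichlet Green function, so that $-\Delta G=8\pi\delta$.

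The possible limits are known [OS, JWYZ, JWY1, AJY]. If $\varepsilon\to0$ with bounded masses, a subsequence converges to $U=\sum_j k_jG(\cdot,x_j)$, with distinct $x_j\in\Omega$ and $k_j\in\mathbb Z\setminus\{0\}$. The point $x_j$ carries the masses $\tau(k_j)$, where
$$\tau(k)=\Big(\tfrac{k(k+1)}2,\tfrac{k(k-1)}2\Big).$$
We call $x_j$ *simple* if $k_j=\pm1$, and a *tower* otherwise. The configuration is a point-vortex equilibrium, that is, a critical point of
$$\mathcal K=\sum_j k_j^2H(x_j,x_j)+\sum_{j\ne l}k_jk_lG(x_j,x_l).$$
Thus $(m_1,m_2)$ tends to a pair of integers $(p,q)$. The basic existence question is which pairs occur.

### Previous results

- In an arbitrary domain, Bartolucci and Pistoia [BaP] obtained $(1,1)$. Bartsch, Pistoia and Weth [BPW, BP] obtained $(2,1)$, $(1,2)$ and $(2,2)$. To my knowledge these are the only pairs with $p,q\ge1$ known in all domains.
- In axially symmetric domains, [BPW] gives all pairs with $|p-q|\le1$.
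- Kuhl [K] found equilibria of any number of vortices in general domains, but his hypotheses exclude the strengths $\pm1$. For vortices of one sign in domains with a hole, see [DKM].
- Grossi and Pistoia [GP] constructed towers of every height in centrally symmetric domains. They conjectured that such towers exist in every domain.
- For the Robin condition $\partial_\nu u+\lambda u=0$ with $\lambda$ large, Figueroa, Iturriaga and Topp [FIT] found two opposite peaks under axial symmetry, or at most one peak per boundary component. Problem (1) is their case $\lambda=\infty$, and it is the only case treated here.
- The degree is known for the scalar mean field equation [CL] and, recently, for the $SU(3)$ Toda system [LLWYZ, HWZ]. For the sinh-Gordon equation, which has infinitely many types of blow-up point, only partial formulas were known [JWY2].

The main obstacle is that three positive vortices and one negative vortex can collide with $\mathcal K$ bounded. Min-max arguments for $\mathcal K$ then lose compactness.

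### New results

Let $\mathcal S_\varepsilon(p,q)$ be the set of solutions of (1) with $|m_1-p|<\frac12$ and $|m_2-q|<\frac12$. Their masses tend to $(p,q)$ as $\varepsilon\to0$. Put
$$n(p,q)=\frac{p+q-(p-q)^2}{2},\qquad \sum_{n\ge0}\omega(n)s^n=\prod_{j\ge1}\frac{1+s^j}{1-s^j}=1+2s+4s^2+8s^3+14s^4+\cdots$$

**Theorem 1.** *Let $p,q\ge1$ be integers. The following hold for all sufficiently small $\varepsilon$.*

*(a) If $(p-q)^2\le p+q$, then $\mathcal S_\varepsilon(p,q)\neq\emptyset$, whatever the domain $\Omega$. If all its elements are nondegenerate, there are at least $\omega(n(p,q))$ of them.*

*(b) If $\Omega$ is not simply connected, then $\mathcal S_\varepsilon(p,q)\ne\emptyset$ with no condition on $p,q$.*

*(c) If $\Omega$ is a disc and $(p-q)^2>p+q$, then $\mathcal S_\varepsilon(p,q)=\emptyset$.*

A property is *generic* if, for each $\Omega_0$, it holds for the images of a residual set of $C^\infty$ embeddings $\overline\Omega_0\to\mathbb R^2$.

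**Theorem 2.** *At every tower $x_j$, the function $U+4k_j\log|z-x_j|$ has vanishing third derivative $\partial_z^3$. In a generic domain there are no towers.*

*Consequently, in a generic domain the solutions in Theorem 1(a),(b) blow up at exactly $p$ positive and $q$ negative simple points, and $\mathcal K$ has a critical point with $p$ strengths $+1$ and $q$ strengths $-1$.*

Genericity cannot be dropped from this statement; see Section 7.

Let $\mathcal R$ be the set of monomials $a^jb^j,\ a^jb^{j-1},\ a^{j-1}b^j$ with $j\ge1$. Jacobi's triple product identity reads
$$\Theta(a,b):=\sum_{k\in\mathbb Z}(-1)^ka^{k(k+1)/2}b^{k(k-1)/2}=\prod_{r\in\mathcal R}(1-r).$$
Let $d_{p,q}(\Omega)$ be the Leray–Schauder index of $\mathcal S_\varepsilon(p,q)$ for small $\varepsilon$.

**Theorem 3.** *We have $\sum_{p,q\ge0}d_{p,q}(\Omega)a^pb^q=\Theta^{\chi(\Omega)}$. For $\rho_1\in(p,p+1)$ and $\rho_2\in(q,q+1)$, the degree of*
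$$-\Delta u=8\pi\Big(\rho_1\frac{e^u}{\int e^u}-\rho_2\frac{e^{-u}}{\int e^{-u}}\Big),\qquad u|_{\partial\Omega}=0,$$
*is the coefficient of $a^pb^q$ in $\Theta^{\chi(\Omega)}/\big((1-a)(1-b)\big)$.*

### Method

In a simply connected domain $d_{p,q}=0$ whenever $n(p,q)>0$, so the degree cannot prove Theorem 1(a). We compute instead the index of the solutions in the disc that are even under a reflection. It equals $\pm\omega(n)$. Smith's inequality turns this number into homology of a sublevel set in the full space. That homology passes to any domain, because any domain lies between two discs.

Product formulas obtained by localization also appear in [HWZ], for the Toda system. Here the local factors are determined by an identity between power series, and no approximate solution is constructed.

## 2. Compactness

The results of this section are essentially in [OS, JWYZ, JWY1, AJY]. We prove the uniform versions that we need. Sequence indices are suppressed, and we pass to subsequences freely.

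Put $\sigma_1=1$ and $\sigma_2=-1$. For a pair $f=(f_1,f_2)$ on a bounded set $V$, write
$$F=f_1+f_2,\qquad g=f_1-f_2,\qquad Ng(x)=-4\int_V\log|x-y|\,g(y)\,dy.$$
The Brezis–Merle inequality [BM] bounds $e^{s|Ng|}$ in $L^1_{\rm loc}$ when $2s\|g\|_1<1$. It implies that $e^{|Ng|}\in L^s_{\rm loc}$ for each fixed $g\in L^1$ and all $s<\infty$. It also gives the following.

**(R)** Suppose the total mass is bounded, and $F\le C\exp\big(4\int|\log|x-y||F(y)\,dy\big)$ on an open set of $F$-mass at most $\frac14$. Then $F$ is uniformly bounded on compact subsets of that set.

Indeed, $F$ is bounded in $L^{3/2}_{\rm loc}$ there, so the exponent is locally bounded.

Call a sequence of positive $C^1$ pairs on a disc $V$ *admissible* if $\int_VF$ is bounded, and if $f_1f_2$ and the gradients of
$$w_i=\log f_i-\sigma_iNg$$
are locally uniformly bounded. Rescalings $r^2f(x_0+r\,\cdot)$, with $r\to0$ and $x_0$ in a compact subset of $V$, are admissible on every disc.

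**Lemma 4.** *Let $f$ be admissible and $f_i\rightharpoonup\mu_i$.*

*(i) Every atom of $\mu_1+\mu_2$ has masses $\tau(k)$ with $k\in\mathbb Z\setminus\{0\}$.*

*(ii) Away from the atoms, $f$ converges locally uniformly. Each $\mu_i$ is either purely atomic or has a positive density everywhere away from the atoms. In the second case $\sigma_ik<0$ at every atom.*

*Proof.* For $X\in C_c^1(V,\mathbb R^2)$, integration by parts and symmetrization, as in [OS], give
$$\int F\operatorname{div}X+\sum_i\int f_i\,X\cdot\nabla w_i=2\iint\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}\,g(x)g(y). \tag{2}$$
Let $0$ be an atom with masses $(\alpha_1,\alpha_2)$. Take $X=\eta(|x|/r)x$, with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. The kernel in (2) is bounded independently of $r$. It equals $1$ on $B_r\times B_r$, vanishes if $|x|,|y|\ge2r$, and is $O(|x|/r)$ if $|x|\le r$ and $|y|\ge 2r$. Passing to the limit and then letting $r\to0$ gives
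$$\alpha_1+\alpha_2=(\alpha_1-\alpha_2)^2. \tag{3}$$
So the masses are $\tau(k)$ with $k$ real and $|k|\ge1$. In particular there are finitely many atoms.

By Jensen's inequality, $w_i$ is locally bounded above. By (R), $f$ is locally bounded away from the atoms, so $Ng$ converges there. Either $w_i\to-\infty$, or $w_i$ converges locally uniformly. In the second case the density of $\mu_i$ near an atom is $|x|^{-4\sigma_ik}e^h$, with $e^{-h}$ locally integrable. By Cauchy–Schwarz, $|x|^{-2\sigma_ik}$ is then locally integrable, so $\sigma_ik\le-1$. This proves (ii).

It remains to show that $k\in\mathbb Z$. We use induction on $\lceil8k^2\rceil$, for all admissible sequences at once. Choose a disc $B$ about the atom whose closure has limiting mass less than $k^2+\frac18$. Let $\varrho$ be the least radius for which some $B_\varrho(x_0)\cap B$ has $F$-mass $k^2-\frac18$. Then $\varrho\to0$ and $x_0\to0$. Translate $x_0$ to $0$, and let $(\lambda_1,\lambda_2)$ be the limit of $\varrho^2f(\varrho\,\cdot)$ on $\mathbb R^2$.

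*The numbers $\lambda_i(\mathbb R^2)$ are integers.* The atoms $y_j$ of this limit have mass at most $k^2-\frac18$, so their strengths $k_j$ are integers by induction. The product of the rescaled densities tends to $0$, so at most one $\lambda_i$ has a density. Suppose $\lambda_1$ has density $e^v$. By (ii),
$$\Delta v+8\pi e^v=8\pi\sum_j|k_j|\delta_{y_j}.$$
The metric $4\pi e^v|dx|^2$ has curvature $1$ and cone angles in $2\pi\mathbb N$. Its developing map is therefore meromorphic on $\mathbb C$. It has finite spherical area, so it is rational, and $\int e^v$ is its degree. (This observation is also used in [LWYZ].)

*No mass is lost in the neck.* The set $B\setminus B_\varrho$ has mass less than $\frac14$. Fix a small $r_0$. By (R) and rescaling, $|\nabla\log f_i|\le C/|x|$ for $4\varrho\le|x|\le r_0$. Let $\ell_i(t)$ be $2t$ plus the mean of $\log f_i$ on $|x|=r=e^t$. Then
$$\ell_i'=2-4\sigma_i\int_{B_r}g+O(r),\qquad\Big|\int_{B_r}g-k\Big|\le\tfrac38 .$$
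Hence $\ell_i'$ has constant sign and $|\ell_i'|\ge\frac14$. The mass of $\{R\varrho<|x|<1/R\}$ is therefore at most a constant times the mass of its first and last dyadic annuli. That mass vanishes when we pass to the limit and then let $R\to\infty$.

So $\alpha_i=\lambda_i(\mathbb R^2)\in\mathbb Z$. ∎

Now consider
$$-\Delta u=8\pi g,\qquad f_i=\kappa_ie^{\sigma_iu+\varphi},\qquad u|_{\partial\Omega}=0,\qquad m_i=\int f_i. \tag{4}$$
Equation (1) is the case $\varphi=0$ and $\kappa_1=\kappa_2=\kappa:=\varepsilon^2/8\pi$.

**Lemma 5.** *Take a sequence of solutions of (4) with $m_i$ and $\kappa_i>0$ bounded above, and with $\varphi$ bounded in $C^2$. Then $u$ is uniformly bounded near $\partial\Omega$. If $\kappa_i\to0$, then $\mu_i$ is purely atomic and $\operatorname{dist}(m_i,\mathbb Z)\to0$. If both $\kappa_i$ stay away from $0$, then $u$ is uniformly bounded.*

*Proof.* Map a neighbourhood of a boundary point conformally onto a half-disc. This changes $\varphi$ by a fixed smooth function. Extend $u$ oddly, and put $f_1(\bar x)=f_2(x)$ and $f_2(\bar x)=f_1(x)$.

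Then $u-Ng$ is harmonic and bounded in $L^1$, so $\nabla w_i$ is locally bounded on each side of the axis. The radial fields used above are tangent to the axis, so (2) and (3) still hold. By symmetry $\alpha_1=\alpha_2$ at the origin, so (3) shows that there is no atom. Now (R) gives the bound near the boundary.

The sequence is admissible in the interior, and $u$ is locally bounded away from the atoms. The remaining claims follow from Lemma 4. In particular, if both $\mu_i$ have a density, then (ii) leaves no atoms. ∎

Suppose the limit is $\sum_j\tau(k_j)\delta_{x_j}$. In (2), take $X$ constant near $x_j$ and zero near the other atoms. We obtain the *balance law*
$$k_j^2\nabla\varphi(x_j)+\sum_lk_jk_l\nabla_xH(x_j,x_l)=4\sum_{l\ne j}k_jk_l\frac{x_j-x_l}{|x_j-x_l|^2}. \tag{5}$$
This derivation works for any kernel $-4\log|x-y|+H(x,y)$ with $H$ smooth. For the Green function and $\varphi=0$, it says that $\nabla\mathcal K=0$.

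## 3. Indices and localization

We use the fixed point index of completely continuous maps, with its additivity, homotopy, product and commutativity properties [GD].

Given a set $V$, a kernel $K$ and a function $\varphi$, define a map on $C(\overline V)^2$ by
$$T(f)=\kappa\,(e^{u+\varphi},e^{-u+\varphi}),\qquad u=\int_VK(\cdot,y)g(y)\,dy.$$
For $\beta=(p,q)\in\mathbb N_0^2$, let $O_\beta=\{f:|\int f_i-\beta_i|<\frac12,\ i=1,2\}$.

Take first $V=\Omega$ and $K=G$. By Lemma 5, for small $\kappa$ the fixed points in $\overline{O_\beta}$ form a compact subset of $O_\beta$. Their index is independent of $\varphi$ and of small $\kappa$. By commutativity it is the usual Leray–Schauder index $d_\beta(\Omega)$.

When the data are invariant under $x\mapsto\bar x$, we may restrict to even functions. We mark the resulting indices by a superscript $e$ and form the series
$$Z(\Omega)=\sum d_{p,q}\,a^pb^q,\qquad Z^e(\Omega)=\sum(-1)^{p+q}d^e_{p,q}\,a^pb^q .$$
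Everything in this section applies to both versions.

### Local series

Let $V$ be a finite union of discs with disjoint closures. Let $K=-4\log|x-y|+H$, with $H$ any smooth function on $\overline V\times\overline V$. Let $\psi$ be smooth with no critical point on $\partial V$, and take $\varphi=t\psi$. Choose an open set $W\Subset V$ containing the critical set of $\psi$, and put
$$O_{\beta,W}=\Big\{f\in O_\beta:\int_{V\setminus W}(|f_1|+|f_2|)<\tfrac14\Big\}.$$

Consider fixed points in $\overline{O_{\beta,W}}$. By (R) they are bounded away from $\overline W$. For $\kappa$ in a compact subset of $(0,\infty)$, Lemma 4 shows that they form a compact set. As $\kappa\to0$ they converge to atomic configurations in $\overline W$ with total masses $\beta$, which satisfy (5).

Now take such configurations with $t\to\infty$, and sum (5) over the atoms that converge to a given point $x_*$. The singular terms cancel in pairs, and the other interaction terms are bounded. Dividing by $t$ gives $\nabla\psi(x_*)=0$.

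So for $t$ large, and then $\kappa$ small, there is no fixed point on $\partial O_{\beta,W}$. All of this is uniform over compact families of data. The index of $T$ on $O_{\beta,W}$ is therefore independent of $t,\kappa,W$ and $H$. It is also invariant under homotopies of $\psi$ with no critical point on $\partial V$.

These indices define series $Z(V,\psi)$ and $Z^e(V,\psi)$. Their constant terms are $1$: for $\beta=0$ there are no atoms, and we may deform $\kappa$ to $0$.

**Lemma 6.**

*(i) $Z(V,\psi)=Z(V',\psi)$ if $V'\Subset V$ is another such union of discs containing the critical set. The same holds for $Z^e$.*

*(ii) Both series are multiplicative under disjoint unions. If $V$ consists of a disc $V_1$ and its disjoint mirror image, then $Z^e(V,\psi)(a,b)=Z(V_1,\psi)(a^2,b^2)$.*

*(iii) Let $\psi$ be a Morse function on $\overline\Omega$ with negative outward normal derivative. Let $V'$ be a union of small discs about its critical points. Then $Z(\Omega)=Z(V',\psi)$, and likewise for $Z^e$.*

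*Proof.* (i) Take $W\Subset V'$ and deform $u$ to
$$\int_{V'}Kg+s\int_{V\setminus V'}Kg,\qquad 0\le s\le1 .$$
By (R), the potential of a fixed point in $\overline{O_{\beta,W}}$ is bounded away from $\overline W$. Thus $f=O(\kappa)$ on $V\setminus V'$, and the preceding analysis holds uniformly in $s$. At $s=0$ the map factors through restriction to $\overline{V'}$. Commutativity gives the claim.

(ii) Choose $H$ so that $K$ vanishes between different components. Then $T$ is a product map. Its fixed point set splits according to the nearly integer masses of the components. Apply additivity and the product formula. An even function on a mirror pair is determined by its restriction to $V_1$, and has twice the mass of that restriction.

(iii) Take $\varphi=t\psi$ in (4). We claim that the atoms of limit configurations cannot approach $\partial\Omega$ as $t\to\infty$.

Suppose they do. Flatten and reflect at a limit point, as in Lemma 5. Each atom $z_j$ in the upper half-disc has an image $\bar z_j$ of strength $-k_j$. The harmonic remainder $u-Ng$ has bounds independent of $t$. Sum the vertical components of the balance law over the atoms $z_j\to0$:
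$$t\sum_jk_j^2\,\partial_2\psi(z_j)+O(1)=-4\sum_{j,l}k_jk_l\frac{\operatorname{Im}(z_j-\bar z_l)}{|z_j-\bar z_l|^2}=-4\int_0^\infty\Big|\sum_jk_je^{isz_j}\Big|^2ds\le0 .$$
This contradicts $\partial_2\psi(0)>0$.

So the atoms approach critical points of $\psi$. For $t$ large and $\kappa$ small, all fixed points in $O_\beta$ then lie in $O_{\beta,W}$, with $W\Subset V'$. Since $0\le G\le C-4\log|x-y|$, the deformation in (i) applies with $V=\Omega$. ∎

## 4. Computation of the indices

Let $Z_+,Z_-,Z_0$ be the local series of $-|x|^2$, $|x|^2$ and $-x_1^2+x_2^2$ on a disc about $0$. Define $Z^e_+,Z^e_-,Z^e_0$ similarly. By homotopy, each nondegenerate maximum, minimum or saddle contributes $Z_+$, $Z_-$ or $Z_0$. In the even setting the same holds for critical points on the axis, provided the saddles decrease along the axis.

For the unit disc $D$, Lemma 6 gives $Z(D)=Z_+$ and $Z^e(D)=Z_+^e$.

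**Proposition 7.** *We have $Z_+=Z_-=Z_0^{-1}=\Theta$, and*
$$Z^e_-=(Z_0^e)^{-1}=\Theta,\qquad Z^e_+=\prod_{r\in\mathcal R}(1+r)=\sum_{n(p,q)\ge0}\omega(n(p,q))\,a^pb^q .$$

*Proof.* **Step 1: two pitchforks.** On the disc of radius $2$ consider
$$\psi_1=-x_1^2+x_2^2-x_2^4,\qquad\psi_2=-x_1^2+x_1^4+x_2^2 .$$
On the boundary, $x\cdot\nabla\psi_1<0<x\cdot\nabla\psi_2$. So $\psi_1$ is homotopic to $-|x|^2$, and $\psi_2$ to $|x|^2$. Both have the model saddle at $0$. The other critical points of $\psi_1$ are a mirror pair of maxima. Those of $\psi_2$ are two minima on the axis. Lemma 6 gives
$$Z_+=Z_0Z_+^2,\qquad Z_-=Z_0Z_-^2,\qquad Z_+^e=Z^e_0\,Z_+(a^2,b^2),\qquad Z^e_-=Z_0^e(Z^e_-)^2 .$$
All these series are invertible. Hence
$$Z_+=Z_-=Z_0^{-1},\qquad Z_0^eZ_-^e=1,\qquad Z^e_+Z^e_-=Z_+(a^2,b^2). \tag{6}$$

**Step 2: supports.** Take $\varphi=\mp t|x|^2$ and $H=0$. Take the scalar product of (5) with $x_j$ and sum over $j$. Since $\sum k_j=p-q$ and $\sum k_j^2=p+q$, we get
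$$\mp2t\sum_jk_j^2|x_j|^2=2\sum_{j\ne l}k_jk_l=-4n(p,q).$$
So $Z_+$ and $Z^e_+$ are supported in $\{n\ge0\}$, while $Z_-$ and $Z^e_-$ are supported in $\{n\le0\}$.

**Step 3: rows and columns.** For (4) in $D$ with $\varphi=0$, Pohozaev's identity reads
$$\tfrac12\oint u_\nu^2=16\pi\big(m_1+m_2-\pi(\kappa_1+\kappa_2)\big).$$
Also $\oint u_\nu=-8\pi(m_1-m_2)$. By Cauchy–Schwarz,
$$(m_1-m_2)^2+\pi(\kappa_1+\kappa_2)\le m_1+m_2 . \tag{7}$$
This proves **Theorem 1(c)**.

Fix $q$ and consider solutions with $|m_2-q|\le\frac12$. By (7), both $m_1$ and $\kappa_1$ are bounded. Keep $\kappa_2=\kappa$ small, and increase $\kappa_1$ from $\kappa$ until no solution remains. By Lemma 5, the solutions along this homotopy form a compact set on which $m_2$ is close to $q$. Therefore
$$\sum_pd_{p,q}(D)=0=\sum_pd^e_{p,q}(D). \tag{8}$$
The same holds for sums over $q$ with $p$ fixed.

The points with $n=0$ are the $\tau(k)$, $k\in\mathbb Z$. For $k\ge1$, the point $\tau(k)$ has the largest $p$ in its row of $\{n\ge0\}$. For $k\le-1$, it has the largest $q$ in its column. So (8) determines the coefficient at each $\tau(k)\ne0$ from coefficients of lower total degree.

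**Step 4: solving.** By (6) and Step 2, $Z_+$ is supported in $\{n=0\}$. By Step 3, it is determined by its constant term. The series $\Theta$ has the same support and constant term. Its row and column sums vanish because of the factors $1-a$ and $1-b$. Hence $Z_+=\Theta$.

We now have $Z^e_+Z^e_-=\Theta(a^2,b^2)$. This determines both factors, by induction on the total degree. Indeed, the product determines the sum of their two coefficients at $\beta$. If $n(\beta)\ne0$, one of the two vanishes by Step 2. If $n(\beta)=0$, Step 3 determines the coefficient of $Z^e_+$.

So it suffices to check that $\prod(1+r)$ and $\Theta$ satisfy all these constraints. Their product is $\prod(1-r^2)=\Theta(a^2,b^2)$. Moreover
$$\prod_{r\in\mathcal R}(1+r)=\Theta(-a,-b)\prod_{j\ge1}\frac{1+(ab)^j}{1-(ab)^j}=\sum_{k\in\mathbb Z}\sum_{n\ge0}\omega(n)\,a^{k(k+1)/2+n}\,b^{k(k-1)/2+n}.$$
Since $(p,q)=\tau(p-q)+(n,n)$ with $n=n(p,q)$, this is the stated series, and it is supported in $\{n\ge0\}$. The factors $1+a$ and $1+b$ make its alternating row and column sums vanish, as (8) requires. ∎

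**Proof of Theorem 3.** Apply Lemma 6(iii). The number of maxima and minima of $\psi$, minus the number of saddles, is $\chi(\Omega)$. Hence $Z(\Omega)=\Theta^{\chi(\Omega)}$.

For the mean field equation, use (4) with $\varphi=0$ and $\kappa_i=\min\{\kappa,\ \rho_i/\int e^{\sigma_iu}\}$, and let $\kappa$ vary. The masses are at most $\rho_i$. So $u$ is bounded in $L^1$, and $\int e^{\sigma_iu}\ge c>0$ by Jensen's inequality. For large $\kappa$ we therefore have the mean field equation.

By Lemma 5, $m_i\ne\rho_i$ whenever $\kappa_i$ is small, and then $\kappa_i=\kappa$. This gives a priori bounds when $\kappa$ stays away from $0$. It also shows that, for small $\kappa$, the solution set is the union of the $\mathcal S_\varepsilon(p',q')$ with $p'\le p$ and $q'\le q$. Summing their indices gives the formula. ∎

We also need the even index of a round annulus $\mathcal A$ centred at $0$. Take $\psi=-(|x|-\rho)^2+\delta x_1$, where $\rho$ is the middle radius and $\delta>0$ is small. Its critical points are a maximum and a saddle that decreases along the axis. Thus
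$$Z^e(\mathcal A)=Z^e_+Z^e_0=\prod_{r\in\mathcal R}\frac{1+r}{1-r}. \tag{9}$$
Every coefficient of this series is positive.

## 5. The energy of blow-up solutions

Put $E(u)=\frac1{16\pi}\int|\nabla u|^2$.

**Lemma 8.** *In the setting of Lemma 5, let $\varphi=0$ and $|\log\kappa_i|\le CL$, where $L\to\infty$. Then*
$$E(u)=\sum_im_i\log(1/\kappa_i)+o(L).$$

*Proof.* Define
$$I=\int F\log^+F,\qquad M(r)=\int_{\{F>r^{-2}\}}F,$$
$$Q(r)=\iint_{|x-y|<r}g(x)g(y),\qquad P(r)=\iint_{|x-y|<r}F(x)F(y).$$
Since $2E=\int ug$ and $\sigma_iu=\log f_i-\log\kappa_i$,
$$2E=I+\sum_im_i\log(1/\kappa_i)+O(1). \tag{10}$$
The difference $G-4\log^+\frac1{|x-y|}$ is bounded when one variable stays in a compact subset of $\Omega$, and is at most logarithmic elsewhere. Also $F$ is bounded near $\partial\Omega$. Hence
$$E=2\int_0^1Q\,\frac{dr}r+O(1),\qquad I=2\int_0^1M\,\frac{dr}r .$$

Let $\Lambda=\log\max F$. If $\Lambda$ is bounded above, then $E$ and $I$ are bounded, and (10) gives the result. So let $\Lambda\to\infty$.

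Rescale by $e^{-\Lambda/2}$ about a maximum point of $F$. The rescaled densities are bounded, so they have bounded logarithmic gradients. This gives $I\ge c\Lambda-C$. By (10), it now suffices to prove that $E-I=o(\Lambda)$.

*Claim.* Suppose that, along a subsequence, $r\to0$ and $P(Rr)-P(r/R)\to0$ for every $R>1$. Then $Q(r)-M(r)\to0$.

Consider a limit $\lambda$ of $r^2F(y+r\,\cdot)$, for any sequence of centres $y$. If $\lambda\ne0$, the centres stay away from $\partial\Omega$, so Lemma 4 applies. By hypothesis $\lambda\otimes\lambda$ is carried by the diagonal. So $\lambda$ is a single atom, of mass $k^2\ge1$.

We can therefore choose a maximal finite family of such atoms, at centres $y_j$ whose mutual distances are $\gg r$. By maximality and Lemma 4(ii), $r^2F\to0$ uniformly outside the discs $B_{r/4}(y_j)$. It follows that $M(r)\to\sum k_j^2$. Pairs with a point outside these discs contribute $o(1)$ to $Q(r)$, and the $j$-th disc contributes $k_j^2+o(1)$. This proves the claim.

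Fix $\eta>0$. By the claim, there is $R>1$ such that, far enough along the sequence, $|Q(r)-M(r)|\le\eta$ whenever
$$r\le1/R\quad\text{and}\quad P(Rr)-P(r/R)\le1/R .$$
Since $P$ is bounded and nondecreasing, the remaining $r\in(0,1)$ have $dr/r$-measure at most $C(R)$. For $r<e^{-\Lambda/2}$ we have $M=0$ and $|Q|\le Cr^2e^\Lambda$. Hence $|E-I|\le\eta\Lambda+C(\eta)$. ∎

## 6. Proof of Theorem 1

Fix $\beta=(p,q)$ with $p,q\ge1$, and let $L=\log(1/\kappa)$ be large.

### A functional that isolates $\mathcal S_\varepsilon(p,q)$

Choose smooth nondecreasing functions $\theta_i$ such that $\theta_i(s)=s$ for $|s-\beta_i|\le\frac14$, and $\theta_i(s)=\beta_i\pm\frac13$ for $\pm(s-\beta_i)\ge\frac12$. Define smooth functions $\Gamma_i$ by $\Gamma_i(L)=0$ and
$$\Gamma_i'(s)=\theta_i(e^{s-L})\ \text{ for } s\le2L,\qquad\Gamma_i'(s)=\tfrac13\ \text{ for } s\ge2L+1,$$
with $\Gamma_i'$ monotone in between. On $\mathcal H=H_0^1(\Omega)$, normed so that $E=\frac12\|u\|^2$, put
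$$J_\Omega(u)=E(u)-\sum_i\Gamma_i(A_i(u)),\qquad A_i(u)=\log\int_\Omega e^{\sigma_iu}.$$

The Moser–Trudinger inequality $A_i\le E+C$ gives $J_\Omega\ge E/3-C(L)$. The functionals $A_i$ are weakly continuous on bounded sets, and $\nabla J_\Omega$ is the identity minus a compact map. So $J_\Omega$ is coercive and satisfies the Palais–Smale condition. Let $c=(p+q-\frac16)L$.

**Lemma 9.** *For large $L$, the functional $J_\Omega$ has no critical value in $[c-\frac L{12},c+\frac L{12}]$. Its critical points above $c$ are exactly the elements of $\mathcal S_\varepsilon(p,q)$. Near them, $\nabla J_\Omega$ is the Leray–Schauder map of (1).*

*Proof.* A critical point solves (4) with $\varphi=0$, $m_i=\Gamma_i'(A_i)$ and $\kappa_i=m_ie^{-A_i}$. By Jensen's inequality $A_i\ge-C$, so Lemma 5 applies. It shows that $m_i$ approaches an integer whenever $A_i\to\infty$.

Along a subsequence with $L\to\infty$, each index $i$ therefore falls into one of three cases. Write $t_i=m_iA_i-\Gamma_i(A_i)$.

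1. $A_i$ is bounded. Then $t_i=(\beta_i-\frac13)L+O(1)$.
2. $m_i\to\beta_i$ and $\kappa_i=\kappa$. Then $A_i=L+O(1)$ and $t_i=\beta_iL+o(L)$.
3. $2L\le A_i\le2L+1$ and $\lim m_i\le\beta_i$. Then $t_i\le2\beta_iL-(\beta_i+\frac13)L+o(L)=(\beta_i-\frac13)L+o(L)$.

By Lemma 8, the critical value is $t_1+t_2+o(L)$. If both indices are in case 2, it equals $(p+q)L+o(L)$, and $u\in\mathcal S_\varepsilon(p,q)$. Otherwise it is at most $(p+q-\frac13)L+o(L)$.

Conversely, the masses of elements of $\mathcal S_\varepsilon(p,q)$ tend to $\beta$. So they lie inside the range where $\theta_i$ is the identity. ∎

Let $Y_\Omega=\{J_\Omega\le c\}$. This set contains $0$, since $J_\Omega(0)=(p+q-\frac23)L+O(1)$. Put
$$B(\Omega)=\dim\widetilde H_*(Y_\Omega;\mathbb F_2)=\dim H_*(\mathcal H,Y_\Omega;\mathbb F_2).$$
By the deformation lemma, $B(\Omega)>0$ implies $\mathcal S_\varepsilon(p,q)\ne\emptyset$. If all elements of $\mathcal S_\varepsilon(p,q)$ are nondegenerate, the Morse inequalities give at least $B(\Omega)$ of them. By Lemma 9, changing $c$ by a bounded amount does not change the homotopy type of $Y_\Omega$.

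### From even solutions to homology

**Lemma 10.** *If $\Omega$ is invariant under $x\mapsto\bar x$, then $B(\Omega)\ge|d^e_\beta(\Omega)|$.*

*Proof.* Fix $L$ and write $J=J_\Omega$. Let $\mathcal H_l$ be the sum of the first $l$ Dirichlet eigenspaces, and let $\Pi_l$ be the orthogonal projection onto it. For large $l$ two facts hold:

- $J\circ\Pi_l\le c+1$ on the bounded set $Y_\Omega$. This follows from $E\circ\Pi_l\le E$ and the weak continuity of the $A_i$.
- $J|_{\mathcal H_l}$ has no critical value in $[c,c+1]$. Otherwise such critical points would converge, as $l\to\infty$, to a critical point of $J$ at one of these levels.

So $Y_l=Y_\Omega\cap\mathcal H_l$ is a compact manifold with boundary, and its inclusion into $\{J\le c+1\}\cap\mathcal H_l$ is a homotopy equivalence. This inclusion factors through $Y_\Omega$ by means of $\Pi_l$. Hence $\dim\widetilde H_*(Y_l;\mathbb F_2)\le B(\Omega)$.

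The reflection acts smoothly on $Y_l$. Its fixed set $Y_l^e$ consists of the even functions and contains $0$. Smith's inequality [Br, Chapter III] states that
$$\dim H_*(Y_l^e;\mathbb F_2)\le\dim H_*(Y_l;\mathbb F_2).$$
Thus $|1-\chi(Y_l^e)|\le B(\Omega)$.

By the Poincaré–Hopf theorem, $\chi(Y_l^e)$ is the Brouwer degree of $\Pi_l\nabla J$ on $Y_l^e$. For large $l$, this is the Leray–Schauder degree of $\nabla J$ on the even part of $\{J<c\}$.

Apply the same argument to a level above all critical values. That sublevel set is contractible, so the total degree on even functions is $1$. Lemma 9 now gives $d_\beta^e=1-\chi(Y^e_l)$. ∎

### From the disc to every domain

**Lemma 11.** *For every $\Omega$ and large $L$, we have $B(\Omega)\ge B(D)$.*

*Proof.* After a translation, $R_1D\subset\Omega\subset R_2D$. Extending a function by zero to a larger domain does not increase $J$, because the $\Gamma_i$ are increasing.

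Write $u_R(x)=u(x/R)$. Dilating both the function and its domain preserves $E$ and shifts $A_i$ by $2\log R$. So it changes $J$ by at most $2(p+q+1)|\log R|$. For a suitable $C$ independent of $L$, we obtain maps
$$\{J_D\le c-C\}\xrightarrow{\ u\mapsto u_{R_1}\ }Y_\Omega\xrightarrow{\ v\mapsto v_{1/R_2}\ }\{J_D\le c+C\}.$$
Their composition is homotopic to the inclusion, through the maps $u\mapsto u_s$ with $R_1/R_2\le s\le1$. By Lemma 9 that inclusion is a homotopy equivalence. So the first map is injective on homology. ∎

**Proof of Theorem 1(a).** Lemmas 10 and 11 and Proposition 7 give
$$B(\Omega)\ge B(D)\ge|d^e_\beta(D)|=\omega(n(p,q))\ge1 .\qquad∎$$

**Proof of Theorem 1(b).** If $\Omega$ has at least two holes, then $\chi(\Omega)<0$. Every coefficient of $\Theta^{\chi(\Omega)}$ is then positive, and Theorem 3 applies.

If $\Omega$ has one hole, it is conformal to a round annulus $\mathcal A$, by a map whose Jacobian is bounded above and below. Under pull-back, $J_\Omega-J_{\mathcal A}$ is bounded independently of $L$. The sublevel sets of the two functionals are therefore interleaved, and Lemma 9 gives $B(\Omega)=B(\mathcal A)$. This number is positive by Lemma 10 and (9). ∎

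## 7. Proof of Theorem 2

### The obstruction to towers

We use the classical second conservation law of the sinh-Gordon equation. For a solution of (1) we have $u_{z\bar z}=-2\pi g$, $g_z=Fu_z$ and $F_z=gu_z$. Hence
$$\partial_{\bar z}\big(u_z^4+4u_{zz}^2\big)=-8\pi\,\partial_z\big(Fu_z^2\big).$$
So the form $(u_z^4+4u_{zz}^2)\,dz-8\pi Fu_z^2\,d\bar z$ is closed in $\Omega$.

Integrate it over a small circle about a blow-up point, which we take to be $0$. On that circle $F\to0$ and $u\to U$ in $C^2$. Thus $U_z^4+4U_{zz}^2$ has zero residue at $0$. Write
$$U_z=-\frac{2k}z+c_0+c_1z+c_2z^2+\cdots$$
The balance law (5) gives $c_0=0$. The residue is then $32k(1-k^2)c_2$. So $c_2=0$ when $|k|\ge2$, which is the first assertion.

### Genericity

Fix $m\geq 1$, nonzero integers $k_1,\dots,k_m$, and $\delta>0$. Call a domain *exceptional* if it contains points $x_1,\dots,x_m$, at distance at least $\delta$ from each other and from the boundary, such that $U=\sum k_jG(\cdot,x_j)$ has $c_0=0$ at every $x_j$ and $c_2=0$ at $x_1$.

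This is a closed condition, since $H$ and its derivatives on compact sets depend continuously on the domain. Countably many choices of $(m,k,\delta)$ cover all domains that admit a tower. So it suffices to approximate any $\Omega$ by domains that are not exceptional.

Let $\Phi_\xi(z)=z+\sum_{s<5m}\xi_sz^s$, with $\xi\in\mathbb C^{5m}$ small. For any configuration $x$ of distinct points of $\Omega$, there is a unique holomorphic coordinate $\zeta_j$ at $x_j$ with
$$U=-4k_j\log|\zeta_j|,\qquad\zeta_j'(x_j)>0 .$$
It depends smoothly on $x$. Expand
$$w=\Phi_\xi-\Phi_\xi(x_j)=\sum_{s\ge1}\alpha_{j,s}(x,\xi)\,\zeta_j^s .$$

The Green function is conformally invariant. So in $\Phi_\xi(\Omega)$, the numbers $c_0$ and $c_2$ at $\Phi_\xi(x_j)$ are nonzero multiples of the coefficients of $w$ and $w^3$ in $\log(\zeta_j/w)$. The first vanishes exactly when $\alpha_{j,2}=0$. Given this, the second vanishes exactly when $\alpha_{j,4}=0$. An exceptional configuration in $\Phi_\xi(\Omega)$ therefore gives a solution of
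$$\alpha_{1,2}=\dots=\alpha_{m,2}=\alpha_{1,4}=0 .$$

These $m+1$ complex equations are affine in $\xi$. Their linear parts are independent, because a polynomial of degree less than $5m$ can have arbitrary $4$-jets at $m$ distinct points. The solutions $(x,\xi)$ thus form a manifold of real dimension
$$2m+10m-2(m+1)=10m-2 .$$
Its projection to $\mathbb C^{5m}$ has measure zero. So $\Phi_\xi(\Omega)$ is not exceptional for almost every small $\xi$.

Hence a generic domain has no towers. In such a domain, any limit of solutions in $\mathcal S_\varepsilon(p,q)$ has $p$ points of strength $+1$ and $q$ points of strength $-1$. By (5), they form a critical point of $\mathcal K$. ∎

### Two remarks

*An explicit counterexample to the conjecture in [GP].* Let $\Omega$ be the image of $D$ under $z+\delta z^4$, with $\delta\ne0$ small. It is bounded and convex, so $H(x,x)$ has a unique critical point [CF]. That point is $0$, where $\alpha_{1,2}=0$ and $\alpha_{1,4}=\delta\ne0$. So no sequence of solutions blows up at a single tower. Theorem 1 shows that the tower masses $\tau(k)$ are nevertheless attained.

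*Genericity is needed.* In the disc, $H=4\log|1-x\bar y|$. Taking the scalar product of (5) with $x_j$ and summing gives
$$\sum_{s\ge1}\Big|\sum_jk_jx_j^s\Big|^2=n(p,q).$$
If $n(p,q)=0$, this forces a single point at the origin. So the disc has no equilibrium of three positive unit vortices and one negative one. When $n(p,q)>0$, I do not know whether an equilibrium of distinct unit vortices exists in every non-generic domain.
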